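# Braid stability in the spectral norm for area-preserving surface maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hutchings proved that the braid type of a finite set of nondegenerate periodic orbits of an area-preserving surface diffeomorphism survives Hamiltonian perturbations that are small in Hofer's norm. We prove that smallness in the Oh–Schwarz spectral norm suffices. Consequently, topological entropy is lower semicontinuous in the spectral norm. The new ingredient is a relation between linking numbers and the Floer barcode. It also shows that the spectral invariant of the fundamental class of a surface equals Connery-Grigg's PSS-image invariant.

## 1. Introduction

We follow the conventions of [Hu]. Let $(\Sigma,\omega)$ be a compact connected surface with an area form, and let $\phi$ be a diffeomorphism preserving $\omega$. We assume that $\phi$ is *boundary-admissible*: it preserves each boundary component and is an irrational rotation near it. Let
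$$Y=[0,1]\times\Sigma\,/\,(1,x)\sim(0,\phi(x)).$$
A *braid* is a link in $Y$ transverse to the fibres of $Y\to S^1$. A finite set of simple periodic orbits of $\phi$ is a braid made of closed orbits of $\partial_t$.

A *Hamiltonian* is a smooth function $H:Y\to\mathbb R$ such that each $H_t$ is locally constant near $\partial\Sigma$. Define $X_H$ by $\omega(X_{H_t},\cdot)=dH_t$, let $\varphi^t_H$ be its flow, and put $\phi_H=\phi\circ\varphi_H^1$. Using the identification $f_H(t,x)=(t,(\varphi_H^t)^{-1}x)$ of mapping tori, we regard periodic orbits of $\phi_H$ as closed orbits of $\partial_t+X_H$ in $Y$. A map is *nondegenerate* if all its periodic orbits, including multiple covers, are nondegenerate.

Let $\widehat\Sigma$ be obtained by capping each boundary component with a disk of any fixed area, so that $\widehat\Sigma=\Sigma$ if $\Sigma$ is closed. Extend $H_t$ over the caps by constants. Let $c(H)$ be the Oh–Schwarz spectral invariant of $[\widehat\Sigma]$ with rational coefficients [Sc, Oh]. The *spectral norm* is
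$$\gamma(H)=c(H)+c(\bar H),\qquad \bar H_t=-H_{1-t}.$$
It satisfies $0\le\gamma(H)\le\|H\|:=\max H-\min H$. It can be arbitrarily small while the Hofer distance from $\phi$ to $\phi_H$ is arbitrarily large. On the disk, for example, take $H$ supported in a small subdisk and with large Calabi invariant.

### Previous results

- Alves and Meiwes [AM] proved Hofer stability for braids of fixed points of Hamiltonian diffeomorphisms. They deduced that entropy is Hofer lower semicontinuous. Grunder [Gr] obtained sharper Hofer bounds for braids of fixed points.
- Hutchings [Hu] treated all periods and all mapping classes. His theorem is Theorem 1 below with $\|H\|$ in place of $\gamma(H)$.
- Connery-Grigg [CG] introduced a spectral invariant $c_{\rm im}\ge c$, defined using only cycles in the image of a chain-level PSS map, and an associated norm $\gamma_{\rm im}\ge\gamma$. He gave a topological formula for $c_{\rm im}$. He deduced from work of Humilière, Le Roux and Seyfaddini [HLS] that $c=c_{\rm im}$ for autonomous Hamiltonians on aspherical surfaces.
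- Alves, Meiwes and Sohn [AMS] proved stability of braids of fixed points, and lower semicontinuity of entropy, with respect to $\gamma_{\rm im}$, for Hamiltonian diffeomorphisms of closed surfaces.

To my knowledge, neither of these last two statements was known for the spectral norm itself.

### New results

**Theorem 1.** *Let $\alpha$ be a finite set of nondegenerate simple periodic orbits of $\phi$. There is $\delta>0$ such that, whenever $\gamma(H)<\delta$ and $\phi_H$ is nondegenerate, $\phi_H$ has a finite set of simple periodic orbits that is isotopic to $\alpha$ as a braid in $Y$.*

The constant also improves. For closed $\Sigma$, Hutchings takes $\delta=\varepsilon/d$, where $\varepsilon$ is an isolation constant and $d$ is the sum of the periods in $\alpha$. We can take $\delta=\varepsilon/k_{\max}$ with the same $\varepsilon$, where $k_{\max}$ is the largest period.

**Corollary 2.** *For every $e>0$ there is $\delta>0$ such that $h_{\rm top}(\phi_H)>h_{\rm top}(\phi)-e$ for every Hamiltonian $H$ with $\gamma(H)<\delta$.*

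**Theorem 3.** *On every closed connected surface, $c(H)=c_{\rm im}([\Sigma];H)$ for all $H$. In particular $\gamma=\gamma_{\rm im}$.*

The main new step is Proposition 4. In the degrees we need, it says that the two ends of a bar have the same linking number with an end of any longer bar. Its proof is a Floer-theoretic version of the classical Morse–Hedlund exchange of arcs between crossing curves. It produces a cycle of optimal action whose orbits all link with one sign (§4). In §5 we insert this cycle into the product maps of Kislev and Shelukhin [KS], as [AMS] do with PSS cycles. The exclusion of multiply covered orbits adapts Hutchings's argument.

## 2. Conventions and standard facts

Until §6, $\Sigma$ is closed. Reparametrizing time, we assume that $H_t=0$ for $t$ near $0$ and $1$. Thus $H$ is also a function on $S^1\times\Sigma$.

Floer's equation on $Z=\mathbb R\times S^1$ is $\partial_su+J_t(\partial_tu-X_H)=0$. Ends with $s\to+\infty$ are *inputs*, and ends with $s\to-\infty$ are *outputs*. In a given trivialization, a nondegenerate orbit has a rotation number $\rho\in\mathbb R$ and Conley–Zehnder index $\lfloor\rho\rfloor+\lceil\rho\rceil$. The number $\rho$ is an integer exactly when the orbit is positive hyperbolic.

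Call $H$ *generic* if its one-periodic orbits are nondegenerate and distinct capped orbits of equal index have distinct actions. The action of $x$ with capping disk $w$ is
$$A(x)=\int_0^1H_t(x(t))\,dt+\int w^*\omega .$$
Let $(C_*,\partial)$ be the Floer complex over $\mathbb Q$ of capped contractible orbits, for a regular $J$, graded by $|x|=\mathrm{CZ}(x)+1$. Each $C_i$ is finite-dimensional. Generators of degree $2$ have $0<\rho<1$. The homology in degree $2$ is $\mathbb Q$, generated by the unit $[\Sigma]$, and $c(H)$ is the least action of a cycle representing it. Recapping on $S^2$ shifts degrees by multiples of $4$, so distinct generators of degrees $1,2,3$ have distinct underlying orbits.

For capped loops $x,y$ with disjoint graphs, the *linking number* $\ell(x,y)$ is the intersection number of the graphs of their cappings in $D^2\times\Sigma$. If $u$ is a cylinder with input $x$ and output $x'$, compatible with the cappings, then its intersection number with the constant cylinder over $y$ is
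$$u\cdot y=\ell(x,y)-\ell(x',y).\tag{1}$$

A finite set of capped loops with disjoint graphs is *negative* if the cappings can be chosen, in their homotopy classes, so that their graphs meet transversely and only negatively. This property is invariant under isotopy of capped braids. In a negative set all linking numbers are $\le0$, and any subset whose linking numbers vanish has cappings with disjoint graphs.

**Flat equations.** Given a punctured Riemann surface $S$ and a smooth map $\theta:S\to S^1$, consider
$$(du-X_{H_\theta}(u)\otimes d\theta)^{0,1}=0.\tag{2}$$
The closed form $\Omega=\omega+d(H_\theta\,d\theta)$ restricts on the graph of a solution to the density $\frac12|du-X_{H_\theta}\otimes d\theta|^2$. Its integral is the *energy* $E(u)$.

We obtain transversality by adding to $H_\theta\,d\theta$ a small compactly supported one-form with values in functions on the fibres. The integral of $\Omega$ over any part of a solution is then at least $-\eta$, where $\eta>0$ is as small as we like.

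We use the standard compactness, gluing and orientation theory for families of such equations, including gluing at a node [PSS, MS, BM]. Sphere bubbles have Chern number at least $2$, so they do not occur in generic moduli spaces of dimension at most one. We also use the following facts, which are special to surfaces.

**(F1)** Two distinct solutions of the same equation meet in isolated points, each of positive intersection index [MS].

**(F2)** Suppose two distinct solutions converge at an end to the same nondegenerate orbit. Their difference is $e^{\lambda s}(e(t)+o(1))$, where $e$ is a nowhere vanishing eigenfunction of the asymptotic operator. The winding number of $e$ is $\le\rho$ at an input and $\ge\rho$ at an output. The same holds for nonzero decaying solutions of the linearized equation [HWZ, Si].

**(F3)** The eigenfunctions with a given winding number span a two-dimensional space whose nonzero elements vanish nowhere. If $\rho\in\mathbb Z$, the two eigenvalues with winding number $\rho$ have opposite signs [HWZ].

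## 3. Linking numbers along the barcode

Let $H$ be generic. By Barannikov's normal form [Ba], the complex $C_3\to C_2\to C_1$ has a basis $\{\hat x\}$, indexed by the generators, with these properties:

- $\hat x$ is a nonzero multiple of $x$ plus terms of lower action;
- $\partial$ sends each basis element to zero or to a basis element, and never sends two of them to the same basis element.

Let $a_1,\dots,a_N$ be the generators of degree $2$ with $\partial\hat a_i\ne0$, and write $\partial\hat a_i=\hat a_i'$. Number them so that the bar lengths $A(a_i)-A(a_i')$ are nondecreasing. Exactly one basis element of degree $2$ is a cycle and not a boundary. Call it $\hat a_{N+1}$. Then $A(a_{N+1})=c(H)$.

**Proposition 4.** *If $i<j\le N+1$, then $\ell(a_i,a_j)=\ell(a_i',a_j)$.*

*Proof.* **Step 1: a family of equations.** For $t_0\in S^1$ and $0<r<1$, slit two copies of $Z$ along $\{0\}\times[t_0,t_0+r]$ and reglue them crosswise. This gives a double cover $\pi:S_{t_0,r}\to Z$ with two branch points. The surface is a sphere with two inputs and two outputs, numbered by the copies of $Z$.

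As $r\to0$ or $r\to1$ the branch points collide. The local model is $w^2=z^2+\tau^2$ with $\tau\searrow0$. So the family extends over the annulus $S^1\times[0,1]$ with nodal fibres on the boundary, and the smoothing parameter of each node runs along a ray. At $r=0$ the fibre consists of two cylinders joined at $(0,t_0)$. At $r=1$ it is the same, with the outputs exchanged.

Choose a smooth family of maps $\kappa_{t_0}:Z\to S^1$, equal to $t_0$ near $(0,t_0)$ and to $t$ outside a small disk about that point. Use equation (2) with $\theta=\kappa_{t_0}\circ\pi$ and almost complex structure $J_\theta$. Near a node this is the ordinary Cauchy–Riemann equation.

Now attach a collar to each boundary circle of the parameter annulus. Over the collars the domain stays nodal, and we deform $\kappa_{t_0}$ to $t$, keeping its value at the node. We also deform the matching condition at the node to
$$g(u_1(0,t_0))=u_2(0,t_0).\tag{3}$$
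Here $u_1$ is the component containing the first input, and $g$ is a generic diffeomorphism close to the identity. On the boundary of the enlarged annulus, solutions are therefore pairs of ordinary Floer cylinders satisfying (3). By Sard's theorem, (3) is a transverse condition. In particular $g(x(t))\ne y(t)$ for all orbits $x,y$ and all $t$. Over the interior of the annulus we add a small generic perturbation.

**Step 2: an operator.** Consider solutions with inputs $x,y$ and outputs $x',y'$, in the homology class determined by the cappings. The Fredholm index is $|x|+|y|-|x'|-|y'|-2$, and there are two parameters. Counting rigid solutions thus defines an operator $K$ on tensor products of the groups $C_i$ which preserves total degree. We use it only for generators of degrees $1,2,3$.

If the perturbation is small enough and $g$ is close enough to the identity, then
$$K\text{ does not increase total action, and strictly decreases it on }x\otimes y\text{ if }x\ne y.\tag{4}$$
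Indeed, suppose solutions with $A(x')+A(y')\ge A(x)+A(y)$ exist for arbitrarily small perturbations. By compactness, equality holds and there is an unperturbed solution of zero energy. Its domain is connected, though possibly nodal, and $(\theta,u)$ maps it into a single trajectory of $\partial_t+X_H$. Hence $x=y$. Only finitely many generators are involved, so (4) follows.

**Step 3: the boundary formula.** Define
$$L(x\otimes y)=\ell(gx,y)\,x\otimes y .$$
For $x\ne y$ the coefficient equals $\ell(x,y)$. Write $\partial_1=\partial\otimes1$ and $\partial_2=1\otimes\partial$, and let $T$ exchange the factors. We claim that, as maps $C_2\otimes C_2\to C_1\otimes C_2$,
$$(\partial_1L-L\partial_1)\pm T(\partial_2L-L\partial_2)=\pm\partial_1K\pm\partial_2K\pm K\partial_1\pm K\partial_2.\tag{5}$$
The values of the five signs will not matter.

To prove (5), count the boundary points of the compactified one-dimensional moduli spaces. Breaking at the four ends gives the right side.

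On the boundary circle on the side $r=0$, the two Floer cylinders have total index one. So $u_2$ is constant at $y$, and $u_1$ is a translate of an index one cylinder $u$ from $x$ to $x'$. As the translation and $t_0$ vary, the solutions of (3) are exactly the intersections of $gu$ with $y$. They carry the fibre product orientation. Up to one overall sign, each therefore counts with the sign of $u$ in $\partial$ times the sign of the intersection. By (1) the total is
$$\langle\partial x,x'\rangle\big(\ell(gx,y)-\ell(gx',y)\big),$$
which is the corresponding entry of $\partial_1L-L\partial_1$. The other boundary circle gives the term with $T$ in the same way.

**Step 4: one matrix entry.** Put $a=a_i$, $a'=a_i'$ and $b=a_j$. Either $\partial\hat b=0$, or $\partial\hat b=\hat b'$ and the ordering of the bars gives
$$A(a)+A(b')\le A(a')+A(b).\tag{6}$$
Apply (5) to $\hat a\otimes\hat b$ and take the coefficient of $\hat a'\otimes\hat b$ in the basis $\{\hat x\otimes\hat y\}$. Terms containing $\hat b'$ are to be omitted if $\partial\hat b=0$.

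The term $\partial_2K$ contributes zero because $\hat b$ is not the boundary of a basis element. Up to sign, the other three terms on the right contribute
$$\langle K(\hat a\otimes\hat b),\hat a\otimes\hat b\rangle,\qquad\langle K(\hat a'\otimes\hat b),\hat a'\otimes\hat b\rangle,\qquad\langle K(\hat a\otimes\hat b'),\hat a'\otimes\hat b\rangle .$$
These vanish by (4) and (6).

For $x\ne y$, the vector $L(\hat x\otimes\hat y)$ equals $\ell(x,y)\,\hat x\otimes\hat y$ plus terms of strictly lower action. The terms with $T$ contribute
$$\langle L(\hat a\otimes\hat b),\hat b\otimes\hat a\rangle\quad\text{and}\quad\langle L(\hat a\otimes\hat b'),\hat b\otimes\hat a'\rangle,$$
which vanish by (6) and because $a\ne b$. Finally, $\partial_1L-L\partial_1$ contributes $\ell(a,b)-\ell(a',b)$. This number is therefore zero. ∎

## 4. An optimal cycle with negative support

**Lemma 5.** *For each $j\le N$, the matrix $M_j=(\langle\partial a_i,a'_{i'}\rangle)_{i,i'\le j}$, taken in the basis of orbits, is invertible.*

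*Proof.* Let $B_{im}$ be the coefficient of $\hat a_m$ in $a_i$, and let $B'_{mi'}$ be the coefficient of $a'_{i'}$ in $\hat a'_m$. The entries of $M_j$ are $\sum_{m\le N}B_{im}B'_{mi'}$. By the Cauchy–Binet formula, $\det M_j$ is a signed sum of products
$$\prod_{i\le j}B_{i,m(i)}B'_{m(i),p(i)},$$
where $m$ is injective and $p$ is a permutation of $\{1,\dots,j\}$.

In a nonzero product, $A(a_{m(i)})\le A(a_i)$ and $A(a'_{m(i)})\ge A(a'_{p(i)})$. So the bars $m(1),\dots,m(j)$ have total length at most that of the $j$ shortest bars. All these inequalities must then be equalities, and genericity gives $m(i)=p(i)=i$. The one remaining product is nonzero. ∎

**Lemma 6.** *For $j\le N$, the capped loops $a_j$ and $a_j'$ are homotopic through capped loops whose graphs avoid $a_{j+1},\dots,a_{N+1}$.*

*Proof.* Write $[x]$ for the homotopy class of $x$ in this sense. Let $j'\in\{j-1,j\}$. By Lemma 5 there are a permutation $p$ of $\{1,\dots,j'\}$ and Floer cylinders $u_i$ from $a_i$ to $a'_{p(i)}$. For $m>j$, formula (1) and Proposition 4 give
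$$\sum_{i\le j'}u_i\cdot a_m=\sum_{i\le j'}\big(\ell(a_i,a_m)-\ell(a'_i,a_m)\big)=0 .$$
By (F1), every $u_i$ avoids $a_m$. Hence the multisets $\{[a_i]\}_{i\le j'}$ and $\{[a_i']\}_{i\le j'}$ agree. Comparing $j'=j$ with $j'=j-1$ gives $[a_j]=[a_j']$. ∎

**Proposition 7.** *For generic $H$, the unit is represented by a cycle $\sigma\in C_2$ of action $c(H)$ whose support is negative.*

*Proof.* By Lemma 5, $\partial$ maps the span of $a_1,\dots,a_N$ isomorphically onto $\partial C_2$. So there is a cycle
$$\sigma=a_{N+1}+\sum_{i\le N}\lambda_ia_i .$$
By the normal form, the highest-action term of a cycle is never one of $a_1,\dots,a_N$, and that of a boundary is never $a_{N+1}$. Thus $\sigma$ has action $c(H)$, and a nonzero multiple of it represents the unit.

On $\{a_1,\dots,a_{N+1}\}$, draw an arrow $b\to a_i$ whenever $i\le N$ and $\langle\partial b,a_i'\rangle\neq0$. Let $R$ be the set of elements reachable from $a_{N+1}$. For $a\in R$, let $h(a)$ be the length of a shortest path from $a_{N+1}$ to $a$.

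Put $I=\{i:a_i\notin R\}$. The matrix $M_N$ is block triangular with respect to $I$ and its complement, so its $I\times I$ block is invertible. The equations $\langle\partial\sigma,a'_{i}\rangle=0$ for $i\in I$ involve only the coefficients indexed by $I$, and so force them to vanish. Hence $\operatorname{supp}\sigma\subset R$.

We show that every $S\subset R$ is negative, by induction on $\sum_{a\in S}h(a)$. This is trivial if $|S|\le1$. Otherwise let $a_j$ be the element of $S$ with the smallest index, so that $j\le N$, and put $S'=S\setminus\{a_j\}$. Choose an arrow $b\to a_j$ with $h(b)=h(a_j)-1$, and a Floer cylinder $u$ with input $b$ and output $a_j'$. By induction, $S'\cup\{b\}$ is negative.

For large $s_0$, the set $S'\cup\{u(s_0,\cdot)\}$ is negative. This is clear if $b\notin S'$. If $b\in S'$, then by (F2) the loop $u(s_0,\cdot)$ is a small push-off of $b$ with winding number $\le0$. Cap it by pushing the capping of $b$ along a small vector field with only transverse negative zeros. The new capping meets all the others negatively.

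Now extend this capping by following $u$ from $s_0$ towards $-\infty$, and extend the other cappings by constant cylinders. We traverse $u$ against its orientation, so all new intersections are negative by (F1). A small perturbation makes them transverse and keeps them negative. Therefore $S'\cup\{a_j'\}$ is negative. By Lemma 6 it is isotopic to $S$. ∎

**Proof of Theorem 3.** Both invariants are continuous in $H$, so we may assume that $H$ is generic. Connery-Grigg's formula [CG, §1] states that
$$c_{\rm im}([\Sigma];H)=\min_X\max_{x\in X}A(x),$$
where $X$ ranges over the maximal negative sets of generators of degree $2$. His conventions correspond to replacing $\omega$ by $-\omega$, so he calls these sets positive.

The inequality $c\le c_{\rm im}$ holds by definition. Here the coefficient field used for $c_{\rm im}$ is irrelevant, because at most one PSS plane has a given output of degree $2$. For two such planes, the intersection number and the asymptotic winding number of their difference would sum to zero, contradicting (F1) and (F2).

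It remains to show that $\operatorname{supp}\sigma$ is maximal. Let $z\notin\operatorname{supp}\sigma$ have degree $2$. On a plane with one input, choose a Hamiltonian one-form, equal to $H\,dt$ on the end, for which a capping of $z$ is a solution. This solution has index $2$. By (F2), nonzero elements of its kernel vanish nowhere. So it is regular, and evaluation at the origin is a local diffeomorphism on its moduli space.

After a small perturbation we therefore have regular data, a generic point $p\in\Sigma$, and a solution $w$ with input $z$ and $w(0)=p$. Counting solutions with $u(0)=p$ computes the coefficient of $[\Sigma]$ in the inverse PSS map, which is nonzero on $\sigma$. So some such $u$ has input $y\in\operatorname{supp}\sigma$. Then $\ell(y,z)=u\cdot w>0$, and $\operatorname{supp}\sigma\cup\{z\}$ is not negative. ∎

## 5. Proof of Theorem 1 for closed surfaces

### 5.1. The constant, and generic choices

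Write $\alpha=\{\alpha_1,\dots,\alpha_q\}$, and let $d$ be the sum of the periods. Fix a compatible complex structure $J$ on the vertical tangent bundle of $Y$. The isolation lemma of [Hu, §2.4] gives $0<\varepsilon<\operatorname{Area}(\Sigma)$ with the following property.

**(I)** For every pair $(\phi_1,J_1)$ sufficiently $C^\infty$-close to $(\phi,J)$, with $\phi_1$ nondegenerate and still having the orbits $\alpha_i$, every nonconstant Floer cylinder with an end on some $\alpha_i$, traversed once, has energy greater than $\varepsilon$.

Put $\delta=\varepsilon/k_{\max}$. Suppose that $\gamma:=\gamma(H)<\delta$ and that $\phi_H$ is nondegenerate.

Under $C^\infty$-small perturbations, the orbits of $\phi_H$ of period at most $k_{\max}$ move by an isotopy, and no new ones appear. So we may perturb $\phi$, keeping $\alpha$, and perturb $H$. We may thus assume that $\phi$ and $\phi_H$ are nondegenerate and that $H$ is generic.

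Adding a function of $t$ to $H$, we arrange $c(H)=c(\bar H)=\gamma/2$. Let $\sigma$ and $\bar\sigma$ be the cycles of Proposition 7 for $H$ and $\bar H$. Fix $\eta>0$ with $4\eta<\varepsilon-k_{\max}\gamma$.

### 5.2. Floer complexes

Let $\mathcal O,\mathcal O'\subset Y$ be the unions of the orbits of $\phi$ and $\phi_H$ of period at most $k_{\max}$. Put
$$\Gamma=H_2\big([0,1]\times Y,\ \{0\}\times\mathcal O\cup\{1\}\times\mathcal O'\big).$$
A cylinder in $Y$ with ends on these orbits has a class in $\Gamma$, additive under concatenation. The map $H_2(Y)\to\Gamma$ is injective.

Let $\mathcal A:\Gamma\to\mathbb R$ be integration of $\omega+d(\lambda H\,dt)$. Here $\lambda$ is the coordinate on $[0,1]$, and $\omega$ is extended to $Y$ so as to annihilate $\partial_t$. We use coefficients in the Novikov completion of $\mathbb Q[\Gamma]$ in the direction $\mathcal A\to+\infty$.

For each period $k$ occurring in $\alpha$, let $Y_k\to\mathbb R/k\mathbb Z$ be the pullback of $Y$. Let $CF_k$ and $CF_k'$ be the Floer complexes of $\phi^k$ and $\phi_H^k$, generated by the closed orbits that are sections of $Y_k$. We define them using generic complex structures pulled back from $Y$, with the one for $\phi$ close to $J$.

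These structures are regular, by the argument of [HN], which we recall. A cylinder with rotation numbers $\rho_\pm$ at its ends has positive index exactly when $\rho_-<\rho_+$ and $[\rho_-,\rho_+]$ contains an integer. This holds for nonconstant somewhere injective cylinders by genericity, and it passes to covers. By (F2) for the adjoint equation, a nonzero cokernel element would have at most $\rho_--\rho_+<0$ zeros, which is impossible.

The group $\mathbb Z/k$ acts on both complexes by signed permutations of the generators. If a generator is an even cover of a negative hyperbolic orbit, an element of its stabilizer acts on it by $-1$ [BM].

### 5.3. Product maps

Let $W=Z\setminus\{(0,\frac12)\}$, with an input end at the puncture having angular coordinate $t'$. Over $W$, use the bundle $\mathbb R\times Y\to Z$, which is trivialized over $0<t<1$. Consider (2) for two maps $\theta:W\to S^1$ with the following values on the ends.

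| | $s\gg0$ | $s\ll0$ | puncture |
|---|---|---|---|
| $\theta_F$ | $0$ | $t$ | $t'$ |
| $\theta_G$ | $t$ | $0$ | $-t'$ |

Near the line $t=0$, we require both maps to take values in the time interval on which $H$ vanishes. Such maps exist because the degrees on the ends match, and (2) is then a well-defined equation for sections. At the puncture it is Floer's equation for $H$ and $\bar H$ respectively.

Pull these equations back to the $k$-fold cover of $W$. Insert $\sigma$, respectively $\bar\sigma$, at each of the $k$ punctures. After a small generic perturbation, counting index zero solutions gives chain maps
$$F:CF_k\to CF_k',\qquad G:CF_k'\to CF_k .$$
A solution $u$ is weighted by the class $[u]\in\Gamma$ obtained by filling each puncture with the reversed capping of its limit $y_j$. By Stokes' theorem,
$$-\eta\le E(u)=\mathcal A[u]+\sum_{j=1}^kA(y_j)\le\mathcal A[u]+k\gamma/2.\tag{7}$$

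**Lemma 8.** *We have $GF=1+\partial Q+Q\partial$, where every class occurring in $Q$ has $\mathcal A\ge-k\gamma-\eta$.*

*Proof.* This is the usual associativity argument; compare [KS]. Glue the two domains. The term $H_\theta\,d\theta$ is then supported in $k$ disjoint disks, each containing one puncture of each kind. Stretch the neck around each disk, inserting on the neck a very small Morse function with a unique maximum $m$.

Each disk computes the product of $\sigma$ and $\bar\sigma$. This product represents the unit, and so equals $m$, the only generator of degree $2$. The count of planes with one output and small Hamiltonian data also equals $m$. Gluing in these planes gives a small perturbation of Floer's equation on the cylinder. We deform it to the unperturbed equation, whose count is the identity.

Let $Q$ be the sum of the resulting chain homotopies. Throughout, the inputs at the punctures have total action at most $k\gamma$, up to an arbitrarily small error, and the curvature is arbitrarily small. The energy identity gives the stated bound. ∎

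### 5.4. Selecting solutions

Let $V_k\subset CF_k$ be spanned by the generators coming from orbits in $\alpha$ of period exactly $k$. The group $\mathbb Z/k$ permutes them freely. Let $F^0$ be the restriction of $F$ to $V_k$, and let $G^0$ be $G$ followed by projection to $V_k$. In both maps, keep only the classes with $\mathcal A\le\varepsilon/2$.

By (I) and Lemma 8, all classes in the $V_k$-to-$V_k$ block of $\partial Q+Q\partial$ have $\mathcal A>\varepsilon-k\gamma-\eta>0$. By (7), all discarded terms of $GF$ have $\mathcal A>\varepsilon/2-k\gamma/2-\eta>0$. Hence
$$G^0F^0=1+(\text{terms with }\mathcal A>0).\tag{8}$$

We can compute $F^0$ and $G^0$ using data pulled back from $W$. Indeed, a solution with an end on a generator of $V_k$ differs from all its nontrivial deck translates. By (F1) it meets them in a discrete set. So a generic perturbation on $W$ makes all such solutions regular.

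The solutions being counted have energy less than $\varepsilon-2\eta$ by (7). They therefore cannot bubble, or break at the end on $\alpha$. Breaking elsewhere would leave a regular component of negative index. So these moduli spaces are compact and regular. Their counts do not change under the further small perturbation needed to define all of $F$ and $G$. From now on we use the pulled-back data. In particular, $F^0$ and $G^0$ are $\mathbb Z/k$-equivariant.

Restrict (8) to invariant elements and take the direct sum over $k$. We obtain a $q\times q$ matrix over $\mathbb Q[\Gamma]$ whose determinant has coefficient $1$ at $0\in\Gamma$. The invariant part of $CF'_k$ has a basis indexed by certain unparametrized, possibly multiply covered, orbits of period $k$. None of them is an even cover of a negative hyperbolic orbit.

The Cauchy–Binet formula now gives *distinct* such orbits $z_1,\dots,z_q$, a permutation $p$, and solutions $u_i$ from $\alpha_i$ to $z_i$ and $v_i$ from $z_i$ to $\alpha_{p(i)}$, such that
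$$\sum_i\big([u_i]+[v_i]\big)=0.\tag{9}$$
After a deck translation of $v_i$, the two parametrizations of $z_i$ agree.

### 5.5. There are no intersections

Fill the punctures with the reversed cappings, concatenate each $u_i$ with $v_i$, and identify the two copies of $\alpha$. This gives a union of tori in $S^1\times Y$. By (9), its projection to $Y$ is null-homologous. Its intersection with $\{\mathrm{pt}\}\times Y$ has class $[\alpha]$. By the Künneth formula, it is homologous to $S^1\times\alpha$.

Let $n$ be a common multiple of the periods, and let $\mathcal T\subset S^1\times Y_n$ be the preimage of these tori. The surface $\mathcal T$ is transverse to the fibres, so its normal bundle is the vertical tangent bundle $\xi$. If $\iota$ is its algebraic number of double points, then
$$[\mathcal T]^2=\langle c_1(\xi),[\mathcal T]\rangle+2\iota .$$
Both homological terms vanish for the preimage of $S^1\times\alpha$. Hence $\iota=0$.

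On the $n$-fold cover, the $u_i$ become $d$ distinct sections $U_1,\dots,U_d$. The $v_i$ become distinct sections $U'_1,\dots,U'_d$, where $U_j'$ continues $U_j$. Cut off all ends far out. For each pair $i<j$, the contribution to $\iota$ is a sum of terms of three kinds.

**(a)** The intersections of $U_i$ with $U_j$, and of $U_i'$ with $U_j'$. These count positively by (F1).

**(b)** For each puncture, minus the linking number of the two capped loops along which the sections were cut. If the limits differ, this term is $\ge0$ by Proposition 7. If they agree, it is minus the winding number of the difference. This is $\ge0$ by (F2), since $0<\rho<1$.

**(c)** If $U_i$ and $U_j$ have the same output, the term
$$\operatorname{wind}(U_i-U_j)-\operatorname{wind}(U'_i-U'_j)$$
from the neck. By (F2) it is $\ge0$, with equality only if both winding numbers equal the rotation number of that orbit.

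Since $\iota=0$, all these terms vanish.

### 5.6. The orbits $z_i$ are simple

Suppose that $z_i$, of period $k$, is the $m$-fold cover of a simple orbit $z$, with $m\ge2$. The $m$ translates
$$u^{(l)}(s,t)=u_i(s,t+lk/m),\qquad l\in\mathbb Z/m,$$
have the same output. Write $u^{(1)}-u^{(0)}=e^{\lambda s}(e(t)+o(1))$ at that end.

Since (c) vanishes, the winding number of $e$ equals the rotation number of $z_i$. So $z_i$ is positive hyperbolic. It is not an even cover of a negative hyperbolic orbit, so $z$ is positive hyperbolic too. By (F3), $e$ is then pulled back from $z$, that is, $e(t+k/m)=e(t)$. It follows that
$$0=\sum_{l\in\mathbb Z/m}\big(u^{(l+1)}-u^{(l)}\big)=e^{\lambda s}\big(m\,e(t)+o(1)\big),$$
a contradiction. Thus $\beta=\{z_1,\dots,z_q\}$ is a set of distinct simple orbits of $\phi_H$.

### 5.7. The isotopy

Since (a) vanishes, the $u_i$ together form an embedded $d$-sheeted multisection of $\mathbb R\times Y$ over $W$. It tends to $\alpha$ as $s\to+\infty$ and to $\beta$ as $s\to-\infty$. It remains to fill in the puncture without creating intersections.

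The distinct limits at the puncture form a subset of $\operatorname{supp}\sigma$. Their linking numbers are zero because (b) vanishes. Since $\operatorname{supp}\sigma$ is negative, they have cappings with disjoint graphs.

Consider the sheets converging to one limit $y$. Again by (b), their differences are asymptotic to eigenfunctions of winding number zero. By (F3), the eigenfunctions of winding number zero define a trivialization of $y^*T\Sigma$, and it extends over the capping. In this trivialization
$$U_i-U_j=e^{\lambda_{ij}s}(e_{ij}+o(1)),$$
where the $e_{ij}$ are nonzero constant vectors. For large $s$, the linear homotopy from the loops $U_j(s,\cdot)$ to the constants $U_j(s,0)$ therefore has no collisions. So these sheets extend as disjoint small push-offs of the capping of $y$.

We obtain an embedded unbranched multisection over all of $Z$. Its slices at constant $s$ form an isotopy of braids between $\alpha$ and $\beta$. This proves Theorem 1 for closed $\Sigma$. ∎

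## 6. Surfaces with boundary

Extend $\phi$ over each cap by the corresponding irrational rotation. Let $O$ be the set of centres of the caps. These are nondegenerate fixed points. We run §5 on $\widehat\Sigma$ for $\alpha\cup O$, with three adjustments.

1. We decrease $\varepsilon$ so that $\varepsilon<a\cdot\operatorname{dist}(\vartheta,\mathbb Z)$ for each cap, where $a$ is its area and $\vartheta$ is its rotation number.

2. On each cap, let $\varrho\in[0,a]$ be the area coordinate. When making $H$ generic, we give it the form $b(t)-\nu(t)\varrho$ on the cap. Here $\nu\ge0$ is small, $\nu_0=\int\nu\,dt>0$, and $\vartheta+\nu_0$ is irrational. The centre $o$, with its constant capping, is then a generator of degree $2$ for $H$. It is also the only periodic point of $\phi_H$ in the cap.

3. In the data on $W$ for $F$, we use perturbations whose fibrewise differential vanishes at the centres. The constant section at $o$ is then a solution of index zero. It is regular, because by (F2) a nonzero kernel element would have at most $\lfloor\vartheta\rfloor+\lfloor\nu_0\rfloor-\lceil\vartheta+\nu_0\rceil=-1$ zeros. Other solutions meet the centres in discrete sets, so transversality for them is unaffected.

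We claim that the solution $u$ of §5.4 with input $o\in O$ is constant. On the bundle of caps, $\Omega=d\varrho\wedge\mu$, where $\mu=d\psi-\nu(\theta)\,d\theta$ is closed and $\psi\in\mathbb R/\mathbb Z$ is the angle. Suppose $u$ is not constant. Apply Stokes' theorem to the primitive $(\varrho-a)\mu$, and use (F1) and (F2). This gives
$$\int_{u^{-1}(\text{cap})}\Omega=a\Big(u\cdot o+\sum_{\text{ends at }o}|\operatorname{wind}-\rho|\Big)\ge a\cdot\operatorname{dist}(\vartheta,\mathbb Z)>\varepsilon .$$
So $E(u)>\varepsilon-\eta$, contradicting the energy bound in §5.4. This proves the claim. It follows that the resulting set of orbits is $\beta\cup O$, with $\beta$ contained in $\Sigma$.

The strands at $O$ are thus constant except over the disk filled in during §5.7. Over that disk they define an element of $\pi_2$ of the ordered configuration space of $|O|$ points in $\widehat\Sigma$. Its image in $\pi_2(\widehat\Sigma)$ under projection to the first point is zero, because the capping of degree $2$ at a centre is the constant one. This projection is a fibration with aspherical fibre, so the element is zero.

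Forgetting the other strands is also a fibration of configuration spaces. By homotopy lifting, we can change the filling so that the strands at $O$ are constant throughout. Hence $\alpha$ and $\beta$ are isotopic in the mapping torus of $\widehat\Sigma\setminus O$.

Finally, compress the punctured caps radially into thin collars of $\partial\Sigma$ that avoid $\alpha$ and $\beta$. This map commutes with $\phi$, so it carries the isotopy into $Y$. Theorem 1 follows. ∎

## 7. Proof of Corollary 2

We argue as in [AM] and [Hu, §1], and may assume $h_{\rm top}(\phi)>0$. A braid $\zeta$ of periodic orbits has an entropy $h(\zeta)$. It depends only on the braid type, and it bounds from below the entropy of every map realizing that type. Moreover, $h_{\rm top}(\phi)$ is the supremum of $h(\alpha)$ over finite sets $\alpha$ of hyperbolic periodic orbits [AM].

Choose such an $\alpha$ with $h(\alpha)>h_{\rm top}(\phi)-e$, and take $\delta$ from Theorem 1. If $\gamma(H)<\delta$ and $\phi_H$ is nondegenerate, then $h_{\rm top}(\phi_H)\ge h(\alpha)$. Any $H$ with $\gamma(H)<\delta$ is a $C^\infty$ limit of such Hamiltonians. Entropy is upper semicontinuous in the $C^\infty$ topology [Ne, Yo], so the same inequality holds for $H$. ∎
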